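\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\title[Radial projections of finite sets]{On radial projections of finite sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\gc}{\operatorname{gcd}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{claim}[equation]{Claim}
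\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\begin{abstract}
We find the sharp exponent for radial projections of finite sets from boundedly many centres. Let $d\geq 2$ and $\epsilon>0$. If $X\subset\R^d$ cannot be covered by countably many hyperplanes, then $X$ contains $m=m(d,\epsilon)$ points $x_1,\ldots,x_m$ such that
\[ \max_{j}|\pi_{x_j}(Y)|\gtrsim_{d,\epsilon}|Y|^{\frac{d}{d+1}-\epsilon}\qquad\text{for all finite }Y\subset\R^d. \]
For $Y\subset\Q^d$, any $m$ rational centres in general position give the same exponent. No finite set of centres gives an exponent larger than $d/(d+1)$. In particular, sufficiently many generic pencils of $N$ lines in the plane have $O_\epsilon(N^{3/2+\epsilon})$ common points. This matches a construction of Roche-Newton and Warren, whose upper bound was $O(N^{11/6})$.
\end{abstract}

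\maketitle
\tableofcontents

\section{Introduction}

A large set can look small from one viewpoint, but it is harder for it to look small from many viewpoints at once. The view from a \emph{centre} $x\in\R^d$ is described by the \emph{radial projection}
\[ \pi_x(y):=\frac{y-x}{|y-x|},\qquad y\neq x, \]
and we abbreviate $\pi_x(Y):=\pi_x(Y\setminus\{x\})$. Given a set $X$ of centres, how large must the largest of the sets $\pi_x(Y)$, $x\in X$, be?

Consider first Borel sets in the plane. Orponen and Shmerkin \cite{OS} proved that if $\Hd Y\leq 1$, then the centres which lower the dimension of $Y$ form a set of dimension at most one. Lines show that this is sharp, and they asked what happens when lines are ruled out. If $\Hd X>0$ and $X$ is not contained in a line, it is now known that
\begin{align}
\label{osw}\sup_{x\in X}\Hd\pi_x(Y)&\geq\min\{\Hd X,\Hd Y,1\},\\
\label{cs}\sup_{x\in X}\Hd\pi_x(Y)&\geq\min\{\tfrac12(\Hd X+\Hd Y),\Hd Y,1\}.
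\end{align}
Orponen, Shmerkin and Wang \cite{OSW} proved \eqref{osw}, and Cs\"ornyei and Stull \cite{CsS} improved it to \eqref{cs}. When $X$ is very small, \eqref{cs} says that about half of the dimension of $Y$ survives. One half is the correct proportion for centres on a line. Is it also correct for centres which avoid lines?

For finite sets, this is a known problem about pencils of lines. Three non-collinear centres easily give $\max_x|\pi_x(Y)|\gtrsim|Y|^{1/2}$. Projective images of a square grid show that no fixed set of collinear rational centres does better. For four non-collinear centres, Chang and Solymosi \cite{ChS} improved the exponent, and Roche-Newton and Warren \cite{RW}, addressing a question of Rudnev, obtained
\begin{equation}\label{rw}\max_{x\in X}|\pi_x(Y)|\gtrsim|Y|^{6/11}.\end{equation}
We are not aware of a better published bound for any fixed number of centres. In the other direction, building on a construction of Alon, Ruzsa and Solymosi \cite{ARS}, they found sets $X$ in general position of any given size for which the exponent is at most $2/3$, see \cite[Theorem 4]{RW}.

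Our first result shows that $2/3$ is the true exponent, and gives its counterpart in every dimension.

\begin{thm}\label{main}
For $d\geq2$ and $\epsilon>0$, there exist $m=m(d,\epsilon)$ and $c=c(d,\epsilon)>0$ with the following property. Assume that either
\begin{enumerate}[(a)]
\item $X\subset\R^d$ cannot be covered by countably many hyperplanes, or
\item $X\subset\Q^d$ cannot be covered by finitely many hyperplanes.
\end{enumerate}
Then there is a subset $X'\subset X$ with $|X'|\leq m$ such that
\begin{equation}\label{goal}\max_{x\in X'}|\pi_x(Y)|\geq c|Y|^{\frac d{d+1}-\epsilon}\end{equation}
for all finite $Y\subset\R^d$.
\end{thm}

The theorem also holds in $\C^d$, if $\pi_x(Y)$ is read as the set of complex lines joining $x$ to $Y\setminus\{x\}$. The second result says that when $Y$ is rational, the centres need not be chosen at all. A set is in \emph{general position} if no $d+1$ of its points lie on a hyperplane.

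\begin{thm}\label{mainQ}
For $d\geq2$ and $\epsilon>0$, there exists $m=m(d,\epsilon)$ with the following property. If $X'\subset\Q^d$ consists of $m$ points in general position, then \eqref{goal} holds for all finite $Y\subset\Q^d$, with $c=c(X',\epsilon)>0$.
\end{thm}

Both results are sharp for every choice of centres, by a variant of the examples in \cite{ARS,RW}.

\begin{proposition}\label{sharp}
For every finite $X\subset\R^d$ and $\epsilon>0$, there are arbitrarily large finite sets $Y\subset\R^d$ with $\max_{x\in X}|\pi_x(Y)|\leq|Y|^{d/(d+1)+\epsilon}$. If $X\subset\Q^d$, one may take $Y\subset\Q^d$.
\end{proposition}

Theorem \ref{main}(b) can be read as an exceptional set estimate. Let $Y_1,Y_2,\ldots\subset\R^d$ be finite sets with $|Y_j|\to\infty$, and let $\sigma<d/(d+1)$. Then finitely many hyperplanes cover
\[ \{x\in\Q^d:|\pi_x(Y_j)|\leq|Y_j|^\sigma\text{ for all large }j\}. \]
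Part (a) has the following consequence for pencils.

\begin{cor}\label{pencils}
Let $\epsilon>0$ and $m\geq m(\epsilon)$. Consider $m$ pencils of $N$ lines in $\R^2$ or $\C^2$, and assume that the $2m$ coordinates of their centres are algebraically independent over $\Q$. Then $O_\epsilon(N^{3/2+\epsilon})$ points lie on a line from every pencil.
\end{cor}

The exponent $d/(d+1)$ comes from the Loomis--Whitney inequality \cite{LW} in dimension $d+1$. In homogeneous coordinates, $\pi_x$ is the linear projection along the vector $x$. So \eqref{goal} would be immediate if $Y$ could be lifted to $\R^{d+1}$ in such a way that points collinear with a centre $x$ have lifts differing by a multiple of $x$. Such a lift can be continued along any path, but a closed path may multiply it by a scalar $\lambda\neq1$. This does happen for three centres in the plane and the Cartesian square of a geometric progression.

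With many centres, we show in three steps that these multipliers are negligible. First, $\lambda$ has much smaller arithmetic height than the points on the path. Second, each multiplier produces two points of $Y$ related by a projective dilation with ratio $\lambda$. Because of the gap in heights, a set with many such pairs can be identified with a set of matrices having long orbits under many groups of dilations. Third, an entropy inequality (Theorem \ref{entropy}) shows that there are no such sets of matrices.

Valuations have long been used in sum-product theory, notably by Bourgain and Chang \cite{BC}. The strategy of moving to a number field, passing to an extremal configuration, and studying it through partitions at every place (random grids at the archimedean ones) comes from OpenAI's proof of the weak pinned distance conjecture \cite{OAI}. Choosing the extremal object by optimising an entropy functional is in the spirit of \cite{GGMT}. We use no theorems from these papers.

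\subsection{An analogue for Hausdorff dimension?}
Our proofs rely on exact collinearity, and we have not been able to extend them to $\delta$-tubes. In particular, they do not improve \eqref{cs}. They do suggest the following question.

\begin{question}
Let $X,Y\subset\R^2$ be Borel sets, where $X$ lies on a circle and $\Hd X>0$. Is $\sup_{x\in X}\Hd\pi_x(Y)\geq\min\{\tfrac23\Hd Y,1\}$?
\end{question}

Two discrete problems also remain open: whether Theorem \ref{mainQ} holds with $\R$ in place of $\Q$, and Rudnev's question about exactly four pencils.

\subsection{Paper outline}
Section \ref{s:red} reduces Theorems \ref{main} and \ref{mainQ} to a colouring problem. Section \ref{s:col} solves this problem using the entropy inequality, which is proved in Section \ref{s:ent}. Section \ref{s:sharp} contains the examples.

\subsection{Notation}
We write $D:=d+1$. For a field $K$, we put $V:=K^D$ and $\PP^d:=\PP(V)$. A point of $\PP^d$, the corresponding line in $V$, and a vector spanning that line are often denoted by the same letter. From now on, $\pi_x(Y)$ is the set of lines joining $x$ to $Y\setminus\{x\}$. Over $\R$, this changes $|\pi_x(Y)|$ by a factor of at most two. Logarithms are natural, and $\Ent$ is Shannon entropy. The notation $A\lesssim_p B$ means $A\leq C(p)B$.

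\section{Reduction to a colouring problem}\label{s:red}

We first recall some facts about heights, for which \cite[Chapters 1--2]{BG} is a reference.

\begin{definition}[Height fields]
A \emph{height field} $K$ is an algebraic closure of one of the following fields with weighted absolute values.
\begin{enumerate}[(i)]
\item The field $\Q$ with its standard absolute values, each of weight one.
\item A rational function field $F(\xi_1,\xi_2,\ldots)$ of characteristic zero, together with numbers $w_i\geq0$. Each irreducible polynomial $P$, up to scalars, gives the absolute value $e^{-\operatorname{ord}_P}$, of weight $\sum_iw_i\deg_{\xi_i}P$. Each $i$ gives the absolute value $e^{\deg_{\xi_i}}$, of weight $w_i$.
\end{enumerate}
\end{definition}

Every computation below takes place in a finite extension of the field in (i) or (ii). The symbol $\sum_v$ denotes the sum over the places of this extension, weighted as above and by the normalised local degrees. Such sums do not depend on the extension, and the \emph{product formula} $\sum_v\log|\lambda|_v=0$ holds for $\lambda\in K^\times$. Put $\omega_v=1$ if $v$ is archimedean, and $\omega_v=0$ otherwise. Then $\sum_v\omega_v\leq1$.

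Let $K_v$ be an algebraic closure of the completion at $v$. On $K_v^D$, its dual and its exterior powers, we use the Euclidean norm if $\omega_v=1$ and the maximum norm otherwise. Linear maps carry the operator norm. For $\lambda\in K^\times$, a subspace $W\subset V$ with basis $u_1,\ldots,u_q$, and $g\in GL(V)$, set
\[ h(\lambda):=\sum_v\log^+|\lambda|_v,\quad h(W):=\sum_v\log\|u_1\wedge\dots\wedge u_q\|_v,\quad s(g):=\sum_vs_v(g), \]
where $s_v(g):=\log(\|g\|_v\|g^{-1}\|_v)$. These numbers are non-negative. The functions $h(\lambda)$ and $s(g)$ are subadditive under products and invariant under inversion. The annihilator $W^\perp$ has the same height as $W$. Moreover, for some $C_0=C_0(d)\geq1$,
\begin{align}
\label{h1}|h(gW)-h(W)|&\leq C_0s(g),\\
\label{h2}h(W\cap W')&\leq h(W)+h(W'),\\
\label{h3}h(\ker(g-c)),\ h(\operatorname{im}(g-c))&\leq C_0(s(g)+1)\quad\text{if $c$ is an eigenvalue of $g$.}
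\end{align}
For duality and \eqref{h2}, see \cite[Section 2.8]{BG}; the proofs are local and apply to both kinds of height field. Inequality \eqref{h1} follows from $\sum_v\log\|g\|_v\leq s(g)$. For \eqref{h3}, note that $\|g-c\|_v\leq2^{\omega_v}\|g\|_v$, that the image is spanned by columns of $g-c$, and that the annihilator of the kernel is spanned by rows.

For $y\in\PP^d$ and $1\leq q\leq D$, define
\[ \eta_q(y):=\inf\{h(W):y\in W,\ \dim W\leq q\}. \]
Thus $h(y)=\eta_1(y)\geq\dots\geq\eta_D(y)=0$. By \eqref{h1}, we have $|\eta_q(gy)-\eta_q(y)|\leq C_0s(g)$. Both parts of Theorem \ref{main} follow from the next statement.

\begin{thm}\label{mainK}
Let $K$ be a height field, let $d\geq 2$ and $\epsilon>0$, and assume that $\eta_d$ is unbounded on $X\subset\PP^d(K)$. Then there is $X'\subset X$ with $|X'|\leq m(d,\epsilon)$ such that \eqref{goal} holds for all finite $Y\subset\PP^d(K)$, with $c=c(d,\epsilon)>0$.
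\end{thm}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{pencils} assuming Theorem \ref{mainK}]
We prove the complex version, which contains the real one.

In case (b), take $K=\overline\Q$. If a rational point lies in a proper subspace of height at most $B$, then it lies in the intersection of the Galois conjugates of that subspace. This intersection is rational, and has height at most $DB$ by \eqref{h2}. There are finitely many such subspaces, so $\eta_d$ is unbounded on $X$. This gives \eqref{goal} for sets $Y$ of algebraic points. The coordinates of any finite $Y\subset\C^d$ generate a $\overline\Q$-algebra. By the Nullstellensatz, this algebra has a homomorphism to $\overline\Q$ which keeps the points of $X'\cup Y$ distinct. The homomorphism preserves collinearity, so it does not increase any $|\pi_x(Y)|$. Hence \eqref{goal} holds for $Y$.

In case (a), we make $\C$ into a height field. Choose $x_1,x_2,\ldots\in X$ so that $x_i$ lies on no hyperplane defined over $F_{i-1}$. Here $F_{i-1}$ is the algebraic closure of the field generated by the coordinates of $x_1,\ldots,x_{i-1}$, and it is countable. Then $x_i$ is a generic point of an irreducible variety over $F_{i-1}$ which spans $\PP^d$, say of dimension $e\geq1$. A general linear section of codimension $e-1$ is an irreducible curve spanning $\PP^d$, see \cite[Proposition 18.10]{Ha}.

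Evaluating $e$ general affine functions at $x_i$ therefore gives a transcendence basis $\Xi_i\cup\{\xi_i\}$ of $F_i$ over $F_{i-1}$ with the following property: $x_i$ lies on an irreducible curve $\Gamma_i$ which spans $\PP^d$ and is defined over $\overline{F_{i-1}(\Xi_i)}$. Extend the union of these bases to a transcendence basis of $\C$ over $\Q$, and let $F$ be generated by its elements other than the $\xi_i$. Then $\C$ is an algebraic closure of $F(\xi_1,\xi_2,\ldots)$.

We can write $h=\sum_iw_ih_i$, where $h_i$ is the height which gives weight one to $\xi_i$ and weight zero to the other variables. The curve $\Gamma_i$ is defined over the constants of $h_i$, and $h_i(x_i)\geq h_i(\xi_i)=1$. Let $\Pi$ be a hyperplane through $x_i$. The coefficients of the Chow form of the zero-cycle $\Gamma_i\cdot\Pi$ are forms of degree $\deg\Gamma_i$ in the coordinates of $\Pi$. Gauss's lemma then gives $h_i(x_i)\leq\deg\Gamma_i\cdot h_i(\Pi)$. Choosing $w_i=i\deg\Gamma_i$, we get $h(\Pi)\geq i$. Every proper subspace can be enlarged to a hyperplane by adding coordinate vectors, and this does not increase its height. So $\eta_d(x_i)\geq i$, and Theorem \ref{mainK} applies.

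For the corollary, apply case (a) to an uncountable set $X\subset\C^2$ all of whose coordinates are algebraically independent. An automorphism of $\C$ carries $X'$ into the given set of centres, and automorphisms preserve \eqref{goal}.
\end{proof}

\subsection{Frames and colourings}
Fix a height field $K$ and $\epsilon\in(0,\frac12)$. Put
\begin{equation}\label{par}\delta:=\frac{\epsilon}{2D},\qquad\theta:=\frac{\delta^2}4,\qquad R:=\lceil2/\delta^2\rceil.\end{equation}
We choose $\gamma>0$ small in terms of $d$ and $R$, and then an integer $r$ large in terms of $d,\epsilon$ and $\gamma$. Finally, put $k:=\lceil dr^{1/d}\rceil+1$. All these parameters depend only on $d$ and $\epsilon$.

\begin{definition}[Frames]
A \emph{frame} consists of $r$ bases $(x_{a,0},\ldots,x_{a,d})$ of $V$, $1\leq a\leq r$, which represent $rD$ distinct points of $\PP^d$ and satisfy (F1)--(F2) below. Write $p_a:=x_{a,0}$, and let $\ell_a\in V^*$ be the functional with $\ell_a(p_a)=1$ which vanishes on $x_{a,1},\ldots,x_{a,d}$.
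\begin{enumerate}
\item[(F1)] Any $D$ of the functionals $\ell_a$ are linearly independent.
\item[(F2)] Forms of degree $k-1$ on $V^*$ take arbitrary values at $\ell_1,\ldots,\ell_r$.
\end{enumerate}
For $\lambda\in K^\times$, the \emph{dilation} $T_a(\lambda)$ is the map $u\mapsto u+(\lambda-1)\ell_a(u)p_a$. In the $a$th basis, it is the matrix $\operatorname{diag}(\lambda,1,\ldots,1)$.
\end{definition}

\begin{lemma}\label{build}
A frame can be built one basis at a time, with each basis taken from any prescribed set of $k+r^d+D$ unused points in general position.
\end{lemma}

\begin{proof}
Suppose that $\ell_1,\ldots,\ell_{a-1}$ have been chosen. Since $\binom{k-1+d}d\geq r$, some non-zero form of degree $k-1$ vanishes at all of them. For each subset of at most $d$ of them, multiply this form by a non-zero linear form vanishing on that subset. The product $G$ has degree at most $k+r^d$. Conditions (F1)--(F2) will hold if $G(\ell_a)\neq0$ at every stage.

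Choose $x_{a,1},\ldots,x_{a,d}$ successively so that $G$ does not vanish identically on the annihilator of the points chosen so far. By general position, the remaining points cut out distinct hyperplanes in that annihilator, so at most $\deg G$ of them are forbidden at each step. Let $p_a$ be any further point.
\end{proof}

Let $A\subset\{1,\ldots,r\}$. In an estimate at a place $v$, the symbol $O_A(1)$ denotes a quantity bounded by a number $c_v$ depending only on $v,d,r$ and the bases with index in $A$, where $\sum_vc_v<\infty$. We agree that $O_\emptyset(1)=0$. For example, $s_v(T_a(\lambda))\leq|\log|\lambda|_v|+O_{\{a\}}(1)$.

To a frame we attach \emph{thresholds} $1\leq B_1\leq\dots\leq B_r$, and we put $B_0:=0$. The number $B_a$ depends only on $d,r$ and the first $a$ bases. It is chosen so large that
\begin{equation}\label{sT}s(T_a(\lambda))\leq2h(\lambda)+B_a,\qquad\lambda\in K^\times,\end{equation}
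and that $B_a\geq2C_A$ for all $A\subset\{1,\ldots,a\}$, where $C_A$ is the constant in \eqref{final} below.

\begin{definition}[Colourings]
Let $1\leq q\leq D$ and $\gamma_q:=\gamma^{D+1-q}$. Distinct points $y,y'\in\PP^d$ are \emph{$(a,q)$-adjacent} if $y'=T_a(\lambda)y$ for a (necessarily unique) $\lambda\in K^\times$, and
\[ h(\lambda)\leq\max\big\{B_a,\ \gamma_q\min\{\eta_q(y),\eta_q(y')\}\big\}. \]
A \emph{$q$-colouring} of an $n$-point set $Y$ consists of partially defined functions $\chi_1,\ldots,\chi_r$ on $Y$ with the following properties.
\begin{enumerate}[(i)]
\item For each $y\in Y$, the value $\chi_a(y)$ is undefined for at most $(D+1-q)\delta r$ indices $a$.
\item Each $\chi_a$ takes at most $n^{2(D+1-q)\delta}$ values, called \emph{$a$-colours}.
\item No two $(a,q)$-adjacent points have the same $a$-colour.
\end{enumerate}
\end{definition}

The main work of the paper goes into the next proposition.

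\begin{proposition}\label{colour}
Fix a frame and an $n$-point set $Y\subset\PP^d(K)$. Then $Y$ has a $1$-colouring in each of the following cases.
\begin{enumerate}
\item[(L)] We have $\eta_d(p_a)>C_0(6RB_{a-1}+1)$ for all $a$, and $h(y)>C_0(11RB_r+1)$ for all $y\in Y$. The number $n$ is large in terms of $d$ and $\epsilon$.
\item[(Q)] We have $K=\overline\Q$, and the frame and $Y$ are rational. The number $n$ is large in terms of $\epsilon$ and the frame.
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorems \ref{mainK} and \ref{mainQ}}
For distinct $x,y\in\PP^d$, put
\[ \gc_v(y,x):=\log\frac{\|y\|_v\|x\|_v}{\|y\wedge x\|_v}\geq0,\qquad\gc(y,x):=\sum_v\gc_v(y,x). \]
This is a generalised greatest common divisor, as in \cite{Si}. A standard auxiliary polynomial argument shows that it is much smaller than $h(y)$ for most centres $x$.

\begin{lemma}\label{gcd1}
Let $X_0$ be the set of points of a frame, and let $k_0:=\lceil\sqrt{2rD}\rceil$. There is an algebraic set $\Gamma\supset X_0$ of dimension at most one, whose components have total degree at most $k_0^d$, such that
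\[ \sum_{x\in X_0}\gc(y,x)\leq k_0h(y)+C(X_0),\qquad y\notin\Gamma. \]
\end{lemma}

\begin{proof}
Let $\Gamma$ be the common zero set of the forms of degree $k_0$ vanishing on $X_0$. The degree bound is B\'ezout's inequality. On a variety of dimension at least two, the forms of degree $k_0$ span a space of dimension at least $\binom{k_0+2}2>|X_0|$. So $\Gamma$ contains no such variety.

Fix a basis for the forms defining $\Gamma$. If $y\notin\Gamma$, then $G(y)\neq0$ for some $G$ in this basis. For $x\in X_0$, the form $G$ lies in the ideal generated by the coordinates of $y\mapsto y\wedge x$. With $A=\{1,\ldots,r\}$, this gives
\[ \gc_v(y,x)\leq k_0\log\|y\|_v-\log|G(y)|_v+O_A(1). \]
By the triangle inequality, $\gc_v(y,x)=O_A(1)$ for all but one $x\in X_0$. So the same upper bound holds for $\sum_x\gc_v(y,x)$. Now sum over $v$ and use the product formula.
\end{proof}

\begin{proof}[Proof of Theorems \ref{mainK} and \ref{mainQ} assuming Proposition \ref{colour}]
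In Theorem \ref{mainK}, the set $X$ contains arbitrarily large subsets in general position on which $\eta_d$ is as large as we wish. Indeed, a point with large enough $\eta_d$ avoids any given finite collection of proper subspaces. So Lemma \ref{build} gives a frame $X_0\subset X$ satisfying the first condition in (L). Put
\[ B_*:=C_0(11RB_r+1)+C(X_0). \]
Choose $x_*\in X$ with $\eta_d(x_*)>2B_*$, and let $X':=X_0\cup\{x_*\}$. In Theorem \ref{mainQ}, let $X_0\subset X'$ be any frame, and define $B_*$ in the same way.

Let $Y$ be finite and non-empty, and put $N:=\max_{x\in X'}|\pi_x(Y)|$. We first discard $O(N)$ points of $Y$. For each component of $\Gamma$, there is a centre $x$ such that the component is not a line through $x$. Hence $|Y\cap\Gamma|\leq k_0^dN$. Next, two points of height at most $B_*$ span a proper subspace of height at most $2B_*$. So, in Theorem \ref{mainK}, the projection $\pi_{x_*}$ is injective on such points. In Theorem \ref{mainQ}, there are only $O_{X'}(1)$ of them. We may therefore assume that $Y\cap\Gamma=\emptyset$, that $h>B_*$ on $Y$, and that $n:=|Y|$ is large. Let $(\chi_a)$ be a $1$-colouring of $Y$.

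Put $\beta:=\gamma^D/(8D)$. Say that an index $a$ \emph{suits} $y\in Y$ if $\chi_a(y)$ is defined, $\ell_a(y)\neq0$, and
\begin{equation}\label{small}\gc(y,x_{a,i})\leq\beta h(y),\qquad0\leq i\leq d.\end{equation}
By (F1) and Lemma \ref{gcd1}, at most $D\delta r+d+2k_0/\beta\leq r/2$ indices fail to suit a given point. So some index $a$ suits half of the points. Among these there is a set $Y_*$ of a single $a$-colour with $n_*:=|Y_*|\geq n^{1-\epsilon}/2$. Write $x_i:=x_{a,i}$.

A \emph{path} is a sequence $y_0,\ldots,y_D\in Y_*$, with repetitions allowed, such that $y_{i+1}$ lies on the line through $y_i$ and $x_i$. We claim that a path is determined by its endpoints.

Fix a vector representing $y_0$. Represent the other points, uniquely, so that $y_{i+1}-y_i\in Kx_i$. In the basis $x_0,\ldots,x_d$, the coordinates are thus replaced one at a time, so the \emph{vector} $y_D$ determines the path. Since $y_{i+1}\wedge x_i=y_i\wedge x_i$, we have
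\begin{equation}\label{step}\log\|y_{i+1}\|_v-\log\|y_i\|_v=\gc_v(y_{i+1},x_i)-\gc_v(y_i,x_i).\end{equation}
Summing over $v$ and using \eqref{small}, we find $\frac12h(y_0)\leq h(y_i)\leq2h(y_0)$ for all $i$.

Let $y_0,y_1',\ldots,y_D'$ be a second path with $y_D'=\lambda y_D$ as vectors. By \eqref{step}, $\log^+|\lambda|_v$ is at most $\sum_i[\gc_v(y'_{i+1},x_i)+\gc_v(y_i,x_i)]$. Consequently,
\[ h(\lambda)\leq4D\beta h(y_0)\leq\gamma_1\min\{h(y_1),h(y_1')\}. \]
Comparing coordinates shows that $y_1'=T_a(\lambda)y_1$. If $\lambda\neq1$, then $y_1$ and $y_1'$ are distinct points, because $\ell_a(y_1)\neq0$ and $y_1\neq p_a$. They are then $(a,1)$-adjacent and have the same $a$-colour, which is impossible. So $\lambda=1$, and the claim follows.

Finally, whenever a line through some $x_i$ contains fewer than $n_*/(2DN)$ of the remaining points of $Y_*$, delete those points. This process deletes at most $n_*/2$ points. At least $(n_*/(2DN))^D$ paths start from any surviving point, and they have distinct endpoints. Hence $(n_*/(2DN))^D\leq n_*$, and $N\gtrsim_d n_*^{d/D}\gtrsim n^{d/D-\epsilon}$.
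\end{proof}

\section{Proof of Proposition \ref{colour}}\label{s:col}

We construct a $q$-colouring by downward induction on $q$. The first step deals with dilations of bounded height.

\begin{lemma}\label{base}
Under \textup{(L)} or \textup{(Q)}, the set $Y$ has a $D$-colouring.
\end{lemma}

\begin{proof}
Since $\eta_D=0$, adjacency here means that $h(\lambda)\leq B_a$. In case (Q), the ratio $\lambda$ is rational. The adjacency graphs then have bounded degree, and we colour them greedily.

Assume (L). Define functions $f_{r+1},f_r,\ldots,f_1$ on $Y$ as follows. Let $f_{r+1}:=0$. Put $f_a(y):=f_{a+1}(y)+1$ if $y$ is $(a,D)$-adjacent to more than $n^\delta$ points $y'\in Y$ with $f_{a+1}(y')\geq f_{a+1}(y)$. Otherwise put $f_a(y):=f_{a+1}(y)$. By induction, if $f_a(y)\geq j$, then at least $n^{j\delta}$ walks of length $j$ start from $y$ and use adjacencies with strictly increasing indices, all at least $a$.

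We claim that $f_1<R$. If not, at least $n^{R\delta}>r^Rn$ such walks of length $R$ start from one point. Two of them, say $(y_i)$ and $(y_i')$, use the same indices and have the same endpoint. Choose $i$ with $y_{i-1}\neq y_{i-1}'$ and $y_i=y_i'$. Let $a$ be the index used at step $i$, and put $z:=y_{i-1}$. We can reach $y'_{i-1}$ from $z$ through $y_i$, or through the starting point. So, in $\PP^d$,
\[ y'_{i-1}=T_a(\lambda)z=gz,\qquad h(\lambda)\leq2B_a,\quad s(g)\leq6RB_{a-1}, \]
where we used \eqref{sT}. Since $y_{i-1}'\neq z$, we have $\lambda\neq1$ and $\ell_a(z)\neq0$.

Write $gz=cT_a(\lambda)z$ as vectors. By \eqref{h3}, the eigenspace $\ker(T_a(\lambda)^{-1}g-c)$ has height at most $C_0(11RB_r+1)<h(z)$. It contains $z$, so it has dimension at least two. It therefore contains a vector $u\neq0$ with $\ell_a(u)=0$. Then $gu=cu$, so $c$ is an eigenvalue of $g$. Also,
\[ (g-c)z=c(\lambda-1)\ell_a(z)p_a\neq0. \]
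Thus $p_a$ lies in the proper subspace $\operatorname{im}(g-c)$, which has height at most $C_0(6RB_{a-1}+1)$. This contradicts (L), and proves the claim.

Leave $\chi_a(y)$ undefined if $f_a(y)>f_{a+1}(y)$. For each $y$, this happens for fewer than $R\leq\delta r$ indices. Among the other points with a given value of $f_{a+1}$, the $(a,D)$-adjacency graph has maximum degree at most $n^\delta$. So $R(n^\delta+1)\leq n^{2\delta}$ colours suffice.
\end{proof}

The inductive step uses the following entropy inequality. Informally, a finite set of linear maps cannot be a union of long pieces of $T_a$-orbits for many indices $a$ at once.

\begin{thm}\label{entropy}
Let $\theta\in(0,1)$ and $\Lambda\geq1$, and fix a frame with $r\geq r_0(d,\theta,\Lambda)$. Let $W$ be a vector space of dimension $q\in\{2,\ldots,D\}$. Let $\cZ$ be a finite set with equivalence relations $\equiv_1,\ldots,\equiv_r$. For $z\in\cZ$, let $M(z)\colon W\to V$ be an injective linear map with image $L(z)$.

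Assume that whenever $z\equiv_az'$ and $z\neq z'$, there is $\lambda\in K^\times$ such that
\begin{equation}\label{hyp}
M(z')\in K^\times T_a(\lambda)M(z),\quad\ell_a|_{L(z)}\neq0,\quad h(\lambda)\geq\max\{B_a,h(L(z))/\Lambda\}.
\end{equation}
Then every random element $Z$ of $\cZ$ satisfies
\[ \frac1r\sum_{a=1}^r\Ent(Z\mid[Z]_a)\leq\theta\Ent(Z)+1, \]
where $[z]_a$ is the $\equiv_a$-class of $z$.
\end{thm}

We postpone the proof to Section \ref{s:ent}. Proposition \ref{colour} follows from Lemma \ref{base} and the next lemma.

\begin{lemma}
Let $2\leq q\leq D$, and let $n=|Y|$ be large in terms of $d$ and $\epsilon$. If $Y$ has a $q$-colouring, then it has a $(q-1)$-colouring.
\end{lemma}

\begin{proof}
Fix a $q$-colouring. Distinct points $y$ and $y'=T_a(\lambda)y$ of the same $a$-colour are not $(a,q)$-adjacent. Using \eqref{sT}, \eqref{h1} and $3C_0\gamma_q\leq1$, we deduce for such points that
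\begin{equation}\label{star}h(\lambda)>B_a,\qquad s(T_a(\lambda))\leq3h(\lambda),\qquad\eta_q(y)\leq2h(\lambda)/\gamma_q.\end{equation}
Call two points \emph{$a$-linked} if they have the same $a$-colour and are $(a,q-1)$-adjacent. In that case we also have
\begin{equation}\label{link}h(\lambda)\leq\gamma_{q-1}\eta_{q-1}(y).\end{equation}

\begin{claim}\label{degenerate}
Every non-empty $Y'\subset Y$ contains a point which, for all but at most $\delta r$ indices $a$, is $a$-linked to at most $n^\delta$ points of $Y'$.
\end{claim}

The claim implies the lemma. Order $Y$ by repeatedly removing such a point, and leave that point uncoloured for its exceptional indices. Then, for each $a$, run through $Y$ in reverse order. Give each point which is still coloured one of $\lfloor n^\delta\rfloor+1\leq n^{2\delta}$ labels, different from the labels already given to the points $a$-linked to it. The pairs (old colour, label) form a $(q-1)$-colouring.

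Suppose that the claim fails for $Y'$. Fix $y_0\in Y'$, and put $\eta:=\eta_{q-1}(y_0)$. Let $\cZ$ be the set of points which can be reached from $y_0$ by at most $R$ links inside $Y'$. We first identify $\cZ$ with a set of linear maps.

Since $y_0$ has a link, \eqref{star} and \eqref{link} give $1\leq\gamma\eta$ and $\eta_q(y_0)\leq2\gamma\eta$. Choose a subspace $W\ni y_0$ with $\dim W\leq q$ and $h(W)\leq3\gamma\eta$. Since $h(W)<\eta$, its dimension is exactly $q$. Along a link, $\eta_{q-1}$ changes by a factor between $1-3C_0\gamma$ and $1+3C_0\gamma$. As $\gamma$ is small, it follows that $\eta/2\leq\eta_{q-1}\leq2\eta$ on $\cZ$. So a chain of at most $R$ links from $y_0$ to $z$ gives
\[ z=gy_0,\qquad s(g)\leq6R\gamma\eta, \]
where $g$ is the product of the dilations along the chain.

If a second chain gives $z=g'y_0$, then $y_0$ lies in an eigenspace of $g^{-1}g'$. By \eqref{h2} and \eqref{h3}, the intersection of this eigenspace with $W$ has height $\lesssim_{d,R}\gamma\eta$. This is less than $\eta$, so the intersection has dimension $q$ and equals $W$. Hence $M(z):=g|_W$ is independent of the chain, up to a scalar.

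Its image $L(z)=gW$ contains $z$ and has height $\lesssim_{d,R}\gamma\eta$. Suppose that $W'\ni z$ has dimension at most $q$, and that $h(W')\leq h(L(z))$. Then $h(W'\cap L(z))<\eta/2\leq\eta_{q-1}(z)$, which forces $W'=L(z)$. Therefore
\begin{equation}\label{hL}h(L(z))=\eta_q(z).\end{equation}

Declare $z\equiv_az'$ if either $z=z'$, or the two points have the same $a$-colour and $M(z')\in K^\times T_a(\lambda)M(z)$ for some $\lambda$. This is an equivalence relation. If $z\equiv_a z'$ and $z\neq z'$, then evaluating at $y_0$ gives $z'=T_a(\lambda)z$, so $\ell_a(z)\neq0$. By \eqref{star} and \eqref{hL}, hypothesis \eqref{hyp} holds with $\Lambda=2\gamma^{-D}$.

Now run a random walk $Z_0=y_0,Z_1,\ldots,Z_R$. At each step, choose $a$ uniformly at random. If the current point is $a$-linked to more than $n^\delta$ points of $Y'$, move to a uniformly chosen one of them. Otherwise stay put. Let $Z_i^a$ be the result of a step from $Z_i$ with a fixed index $a$. For $i<R$, we have $Z_i^a\equiv_aZ_i$. Thus
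\[ \Ent(Z_i^a)\geq\Ent([Z_i]_a)+\Ent(Z_i^a\mid Z_i)=\Ent(Z_i)-\Ent(Z_i\mid[Z_i]_a)+\Ent(Z_i^a\mid Z_i). \]
Since the claim fails, the average over $a$ of the last term is at least $\delta^2\log n$. Concavity of entropy and Theorem \ref{entropy} now give
\[ \Ent(Z_{i+1})\geq\Ent(Z_i)+(\delta^2-\theta)\log n-1. \]
By \eqref{par}, we obtain $\Ent(Z_R)\geq\frac32\log n-R>\log n$. This is impossible, because $Z_R$ takes at most $n$ values.
\end{proof}

\section{Proof of Theorem \ref{entropy}}\label{s:ent}

Assume that the theorem fails. Let $\mu$ be a probability measure on $\cZ$ which maximises
\[ \Phi(\mu):=\frac1r\sum_a\Ent(Z\mid[Z]_a)-\theta\Ent(Z),\qquad Z\sim\mu. \]
Then $\Phi(\mu)>1$. Given $Z\sim\mu$, sample $Z_a$ from $\mu$ conditioned on $[Z]_a$, for each $a$. Each $Z_a$ again has law $\mu$. Put
\[ A:=\{a:Z_a\neq Z\},\qquad L:=L(Z). \]
For $a\in A$, let $\lambda_a$ be given by \eqref{hyp} for the pair $(Z,Z_a)$. For $a\notin A$, put $\lambda_a:=1$. Finally, let $Z':=Z_a$ for an independent, uniformly chosen index $a$.

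We will compare two estimates at each place. Maximality makes the step $Z\mapsto Z'$ expand, so the distortion of $M(Z)$ is at most a constant times the size of one step. On the other hand, almost all of the $r$ available steps increase the distortion. Since $Z'$ and $Z$ have the same law, this forces the distortion to be comparable to at least $r$ steps. We begin with the expansion.

\begin{lemma}\label{expand}
We have $\E(|A|\mid Z)\geq\theta r/2$. Also, if $E\subset\cZ$ and $\mu(E)\leq1-1/(2D)$, then
\[ \mu(E)\lesssim_{d,\theta}\Prob(Z\in E,\ Z'\notin E). \]
\end{lemma}

\begin{proof}
On the support of $\mu$, put
\[ \varphi(z):=\frac1r\sum_a\log\frac{\mu([z]_a)}{\mu(z)}-\theta\log\frac1{\mu(z)}. \]
Then $\Phi(\mu)=\sum_z\mu(z)\varphi(z)$ and $\partial\Phi/\partial\mu(z)=\varphi(z)+\theta$. By maximality, $\varphi$ is constant on the support, and so $\varphi=\Phi(\mu)>1$. Let $f$ be the proportion of indices $a$ with $\mu([z]_a)\geq2\mu(z)$. Then
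\[ 1<\varphi(z)\leq\log2+(f-\theta)\log(1/\mu(z)). \]
Hence $f>\theta$, which proves the first assertion.

Next, assume $\mu(E)>0$, and let $\mu_E,\mu_{E^c}$ be the conditioned measures. The chain rule gives
\[ \Phi(\mu)=\mu(E)\Phi(\mu_E)+\mu(E^c)\Phi(\mu_{E^c})+\frac1r\sum_a\Ent(1_E(Z)\mid[Z]_a)-\theta\Ent(1_E(Z)). \]
Let $H_2$ be the binary entropy function, and let $P:=\mu(E\mid[Z]_a)$ with $a$ uniform. Maximality yields $\E H_2(P)\geq\theta H_2(u)$, where $u:=\min\{\mu(E),\mu(E^c)\}$.

The probability in the statement is $b:=\E[P(1-P)]$. Since $\min\{P,1-P\}\leq2P(1-P)\leq\frac12$, concavity gives $H_2(2b)\geq\theta H_2(u)$. For $t\leq\frac12$ we have $t\log\frac1t\leq H_2(t)\leq2t\log\frac1t$. Hence
\[ H_2(cu)\leq2c\,(1+\log_2\tfrac1c)H_2(u)<\theta H_2(u) \]
for small $c=c(\theta)>0$. It follows that $2b>cu\geq c\mu(E)/(2D)$.
\end{proof}

For the next two lemmas, fix a place $v$, and omit it from the norms. An injective linear map $M\colon K_v^q\to K_v^D$ is diagonal in suitable orthonormal bases, with entries of absolute values $\sigma_1\geq\dots\geq\sigma_q>0$. At a non-archimedean place, an orthonormal basis means a basis of the unit ball over the valuation ring, and this is the Smith normal form. Define the \emph{distortion}
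\[ \kappa(M):=q\log\|M\|-\log\|{\wedge^q}M\|=\sum_j\log(\sigma_1/\sigma_j)\geq0. \]
It does not change if $M$ is multiplied by a scalar.

Fix $\zeta>0$. Identify $W\otimes K_v$ with $K_v^q$ in such a way that $\E\kappa(M(Z))$ is within $\zeta$ of its infimum over all linear identifications.

\begin{lemma}\label{upper}
With this identification,
\[ \E\kappa(M(Z))\lesssim_{d,\theta}\zeta+\omega_v+\frac1r\sum_a\E s_v(T_a(\lambda_a)). \]
\end{lemma}

\begin{proof}
Put $\rho_0:=2\zeta+3q\omega_v$. We first show that no vector is strongly contracted by almost all of the maps. Precisely, for $\rho>\rho_0$ and any unit vector $w$,
\begin{equation}\label{balance}\mu\{z:\|M(z)w\|\leq2^{\omega_v}e^{-\rho}\|M(z)\|\}\leq1-\frac1{2q}.\end{equation}
The value group is dense, so after decreasing $\rho$ slightly we may assume that $e^{-\rho}=|\tau|$ with $\tau\in K_v$. Complete $w$ to an orthonormal basis, and let $u:=\operatorname{diag}(1,\tau,\ldots,\tau)$ in this basis. We always have $\|M(z)u\|\leq\|M(z)\|$. On the set $E$ in \eqref{balance}, we have $\|M(z)u\|\leq3^{\omega_v}e^{-\rho}\|M(z)\|$. By the choice of identification,
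\[ -\zeta\leq\E\kappa(M(Z)u)-\E\kappa(M(Z))\leq(q-1)\rho-q\mu(E)(\rho-\omega_v\log3). \]
Since $\rho>\rho_0$, we have $(q-1)\rho+\zeta\leq(q-\frac12)(\rho-\omega_v\log3)$. This proves \eqref{balance}.

Fix $1\leq j<q$. For $M(z)$, let $\alpha(z):=\log(\sigma_j/\sigma_{j+1})$, and let $U(z)\subset K_v^q$ be the span of the last $q-j$ vectors of the diagonalising basis. It suffices to bound $\E\alpha(Z)$. We measure the distance between subspaces of equal dimension by
\[ \dist(U,U'):=\sup\{\dist(w,U'):w\in U,\ \|w\|=1\}. \]
Suppose that $M(z')=TM(z)$ up to a scalar, and put $s:=s_v(T)$. The singular values $\sigma'_i$ of $TM(z)$ lie between $\sigma_i/\|T^{-1}\|$ and $\|T\|\sigma_i$. For a unit vector $w\in U(z)$, we also have
\[ \sigma_j'\dist(w,U(z'))\leq\|TM(z)w\|\leq\|T\|\sigma_{j+1}. \]
Therefore,
\begin{equation}\label{lip}\alpha(z')\geq\alpha(z)-s,\qquad\dist(U(z),U(z'))\leq e^{s-\alpha(z)}.\end{equation}

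For $\rho>\rho_0$, partition the Grassmannian into cells of diameter at most $e^{-\rho}$. If $\omega_v=0$, the distance is an ultrametric, and we use closed balls of radius $e^{-\rho}$. If $\omega_v=1$, we identify subspaces with orthogonal projections, and use a randomly translated grid in the space of matrices. In both cases, two subspaces at distance $t\leq e^{-\rho}$ are separated with probability $\lesssim_d\omega_ve^\rho t$.

For a cell $Q$, let $E_Q:=\{z:\alpha(z)\geq\rho,\ U(z)\in Q\}$. Take a unit vector $w$ in any member of $Q$. Then $E_Q$ is contained in the set in \eqref{balance}, so Lemma \ref{expand} applies to $E_Q$. Sum over $Q$, average over the partition, and use \eqref{lip}. Writing $\alpha:=\alpha(Z)$ and $s:=s_v(T_a(\lambda_a))$ with $a$ uniform, we get
\[ \Prob(\alpha\geq\rho)\lesssim_{d,\theta}\E\big[1_{\{\alpha-s<\rho\leq\alpha\}}+\omega_ve^{\rho+s-\alpha}1_{\{\rho\leq\alpha-s\}}\big]. \]
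Integrating over $\rho>\rho_0$ gives $\E\alpha\lesssim_{d,\theta}\rho_0+\E s+\omega_v$.
\end{proof}

The opposite estimate has an error term which measures how close $L$ comes to lying in $\ker\ell_a$. If $\ell|_L\neq0$, put
\[ \gc_v(L,\ell):=\log\frac{\|\ell\|_v}{\|\ell|_L\|_v}\geq0,\qquad\gc(L,\ell):=\sum_v\gc_v(L,\ell). \]

\begin{lemma}\label{lower}
We have
\[ \sum_a\E\log^+|\lambda_a|_v\leq D^2\,\E\kappa(M(Z))+D\,\E\sum_{a\in A}\gc_v(L,\ell_a)+\E\,O_A(1). \]
\end{lemma}

\begin{proof}
Write $M:=M(Z)$. For $a\in A$, put $M_a:=T_a(\lambda_a)M$, and define the non-negative numbers
\[ c_a:=\log\frac{\|\ell_a\|\|M\|}{\|\ell_a\circ M\|},\qquad c_a':=\log\frac{\|p_a\|\|M\|}{\|p_a\wedge M\|}. \]
Here $p_a\wedge M$ is the map $w\mapsto p_a\wedge Mw$. We have $\ell_a\circ M_a=\lambda_a\,\ell_a\circ M$ and $p_a\wedge M_a=p_a\wedge M$. Using the first identity if $|\lambda_a|\geq1$, and the second otherwise, we find
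\[ \log\|M_a\|\geq\log\|M\|+\log^+|\lambda_a|-c_a-c_a'. \]
The matrix $\wedge^qT_a(\lambda)$ is an affine function of $\lambda$, so
\[ \log\|{\wedge^q}M_a\|\leq\log\|{\wedge^q}M\|+\log^+|\lambda_a|+O_A(1). \]
Since $q\geq2$, these two bounds give
\begin{equation}\label{drift}\kappa(M(Z_a))-\kappa(M(Z))\geq\log^+|\lambda_a|-q(c_a+c_a')-O_A(1).\end{equation}

Choose a unit vector $w$ with $\|Mw\|=\|M\|$. By (F1), no $D$ of the functionals $\ell_a$ can all be small at $Mw$, relative to $\|Mw\|$. So $c_a=O_A(1)$ for all but $d$ indices $a\in A$. Likewise, the points $p_a$ are distinct, so $c_a'=O_A(1)$ for all but one index.

For the exceptional indices, we use $\|\ell_a\circ M\|\geq\sigma_q\|\ell_a|_L\|$ and $\|p_a\wedge M\|\geq\sigma_q\|p_a\|$. The second bound holds because $\dim L\geq2$, so $L\otimes K_v$ contains a unit vector $u$ with $\|p_a\wedge u\|=\|p_a\|$. As $\log(\sigma_1/\sigma_q)\leq\kappa(M)$, we obtain
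\[ \sum_{a\in A}(c_a+c_a')\leq D\kappa(M)+\sum_{a\in A}\gc_v(L,\ell_a)+O_A(1). \]
Now sum \eqref{drift} over $a\in A$ and take expectations. The left side has mean zero, because $Z_a=Z$ for $a\notin A$, and every $Z_a$ has the same law as $Z$.
\end{proof}

The error term is controlled by a version of Lemma \ref{gcd1} for subspaces. This is where (F2) is used.

\begin{lemma}\label{gcd2}
Let $A\subset\{1,\ldots,r\}$, and let $L\subset V$ be a subspace of dimension $q\geq2$ with $\ell_a|_L\neq0$ for all $a\in A$. Then
\[ \sum_{a\in A}\gc(L,\ell_a)\leq dk^{d-1}h(L)+\sum_vO_A(1). \]
\end{lemma}

\begin{proof}
We may assume that $A\neq\emptyset$ and $L\neq V$. Put $j:=\dim L^\perp\in\{1,\ldots,d-1\}$.

The forms of degree $k$ vanishing at the points $\ell_a$, $a\in A$, have no other common zero $\ell\in\PP(V^*)$. Indeed, take a linear form $u$ which vanishes at $\ell$ but at none of these $\ell_a$, and a linear form $u'$ with $u'(\ell)\neq0$. By (F2), there is a form $G_0$ of degree $k-1$ such that $(u')^k-uG_0$ vanishes at all these $\ell_a$. It does not vanish at $\ell$.

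We can therefore choose $j$ such forms with no common zero on $\PP(L^\perp)$. Their zero set has pure codimension $j$ and degree at most $k^j$. Its Chow form (see \cite[Chapter 3]{GKZ}) is a form $G$ of degree at most $k^{d-1}$ in the Pl\"ucker coordinates of $j$-dimensional subspaces of $V^*$. It vanishes on every such subspace containing some $\ell_a$, $a\in A$, and $G(L^\perp)\neq0$. The forms of degree at most $k^{d-1}$ with this vanishing property span a finite-dimensional space which does not depend on $L$. So we may take $G$ from a fixed homogeneous basis of that space.

At a place $v$, normalise $\ell_a$ to have norm one. Its distance from $L^\perp$ is then $t:=e^{-\gc_v(L,\ell_a)}$. If $t<2^{-\omega_v}$, choose an orthonormal basis of $L^\perp$ whose first vector is parallel to a nearest point to $\ell_a$. Replacing that vector by the corresponding multiple of $\ell_a$ moves the unit Pl\"ucker vector by at most $2^{\omega_v}t$, and takes it to a zero of $G$. Hence, writing $L^\perp$ also for a Pl\"ucker vector,
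\[ \gc_v(L,\ell_a)\leq\deg G\cdot\log\|L^\perp\|_v-\log|G(L^\perp)|_v+O_A(1). \]
For $t\geq2^{-\omega_v}$, this bound is trivial. By (F1), we have $\gc_v(L,\ell_a)=O_A(1)$ for all but $d$ indices $a\in A$. Summing over $a$ and $v$, and using the product formula and $h(L^\perp)=h(L)$, proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{entropy}]
Put $S:=\sum_{a\in A}h(\lambda_a)$. By \eqref{sT} and \eqref{hyp}, we have $\sum_as(T_a(\lambda_a))\leq3S$. Combine Lemmas \ref{upper} and \ref{lower}, let $\zeta\to0$, and sum over $v$. Together with Lemma \ref{gcd2}, this gives
\begin{equation}\label{final}\E S\leq C(d,\theta)\Big(1+\frac{\E S}r\Big)+Ddk^{d-1}\,\E h(L)+\E\,C_A.\end{equation}
Here $C_A$ is the total of the errors $O_A(1)$. It depends only on $d,r$ and the bases with index in $A$, and $C_\emptyset=0$.

If $A\neq\emptyset$, then the choice of thresholds and \eqref{hyp} give $C_A\leq B_{\max A}/2\leq S/2$. Also, \eqref{hyp} and Lemma \ref{expand} give
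\[ \E(S\mid Z)\geq\frac{\theta r}2\max\{1,h(L)/\Lambda\}. \]
In particular $\E S>0$. Dividing \eqref{final} by $\E S$, we conclude that
\[ \frac12\leq C(d,\theta)\Big(\frac2{\theta r}+\frac1r\Big)+\frac{2Dd\Lambda k^{d-1}}{\theta r}\lesssim_{d,\theta,\Lambda}r^{-1/d}. \]
This is a contradiction for $r\geq r_0(d,\theta,\Lambda)$.
\end{proof}

\section{Proof of Proposition \ref{sharp}}\label{s:sharp}

Let $G_j\subset\R$ be the additive group generated by the monomials of degree at most $j$ in the coordinates of the points of $X$. It is free, of some rank $\rho_j\geq1$. The ranks grow at most polynomially, so we can fix $j$ with $\rho_{j+1}\leq(1+\epsilon)\rho_j$. Fix a basis of $G_j$, and let $P\subset G_j$ consist of the elements whose coefficients lie in $\{1,\ldots,n\}$. Put
\[ Y:=\{[w+u]:u\in P^D\}\subset\PP^d(\R). \]
We choose $w\in\Q^D$ outside finitely many proper affine subspaces, so that these are $n^{D\rho_j}$ distinct points of $\R^d\setminus X$. If $X$ is rational, then so is $Y$.

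For $x=[1:x_1:\dots:x_d]\in X$, the line through $x$ and $[w+u]$ is determined by the $d$ numbers $u_i-u_0x_i$. Each of them lies in $G_{j+1}$, with coefficients of size $O(n)$ in a fixed basis. Hence
\[ |\pi_x(Y)|\lesssim_{X,\epsilon}n^{d\rho_{j+1}}\leq|Y|^{(1+\epsilon)d/D}. \]
Since $d/D<1$, the proposition follows by taking $n$ large. \qed

\end{document}
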